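\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\numberwithin{equation}{section}
\newcommand\bbR{\mathbb R}
\newcommand\bbS{\mathbb S}
\newcommand\CIc{{\mathcal C}^{\infty}_c}
\newcommand\CI{{\mathcal C}^{\infty}}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cX{\mathcal X}
\newcommand\Id{\operatorname{Id}}
\newcommand\supp{\operatorname{supp}}
\newcommand\dist{\operatorname{dist}}
\newcommand\ang[1]{\langle #1\rangle}

\begin{document}
\title{Generalized backscattering and double reflection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using double reflection from weak and distant oscillations, we show that in
every dimension $n\ge3$ the backscattering amplitude of a real, smooth,
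short-range potential can be prescribed arbitrarily, at all positive
energies at once. The potential itself can also be prescribed on any ball.
In particular there are non-zero real potentials on $\bbR^3$ which have no
bound states and no backscattering. The construction applies to generalized
backscattering as well. For compact supports we show that the modified
backscattering map of Melrose and Uhlmann on $\bbR^3$ is not locally
injective at some real smooth potential, which answers their question in
the negative.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

The scattering amplitude of a real short-range potential $V$ on $\bbR^n$
determines $V$ (see \cite{EW}). In the inverse backscattering problem only
the part of the amplitude with outgoing direction opposite to the incoming
direction $\theta$ is given. Melrose and Uhlmann \cite{MU} allow more
generally the outgoing direction $S\theta,$ where $S$ is orthogonal and
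$\Id-S$ is invertible. In either case the data form a complex function $b_V$
on $\bbR^n\setminus0,$ equal to first order to the Fourier transform of $V.$
Since the unknown is one real function, one expects $b_V$ to determine $V$
and to satisfy strong compatibility conditions. At the least one expects
that $b_V=0$ implies $V=0.$

All of these expectations fail for short-range potentials. Let $n\ge3,$ let
$U\in\CIc(\bbR^n)$ be real and let $g$ be any continuous complex function on
$\bbR^n\setminus0.$ Theorem~\ref{main} in Section~\ref{s.main} provides a
real smooth $W,$ vanishing on a ball as large as we please, with
\begin{equation}
|W(x)|\le\epsilon|x|^{-\frac{n+2}4},\qquad b_{U+W}=g.
\label{i.1}\end{equation}
At this rate of decay the amplitude is a priori only a distribution, so the
second statement needs an interpretation. It holds in three senses. The
amplitude of $U+W$ is continuous outside a closed null set of momentum
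transfers, and there it restricts to $g.$ If the potential is screened by
any smooth cutoff, and the cutoff is then removed, the backscattering data
converge to $g$ as distributions on all of $\bbR^n\setminus0.$ For true
backscattering they also converge to $g$ at every point. With $g=0,$ any
smooth compactly supported potential is hidden from backscattering, at all
energies, by an arbitrarily weak real potential placed arbitrarily far away.

The basic object is a weak, curved version of the dihedral corner reflector
used in radar. Two packets of oscillations at distance $R,$ of height
$R^{-(n+2)/4},$ return a doubly reflected wave of size one which appears to
come from the origin. Their single reflections are large but occupy a thin
set of momentum transfers, and are cancelled in turn by reflectors further
out. The idea of removing an error by the quadratic interaction of new
oscillations is that of Nash \cite{Na}; see \cite{DS}, and \cite{Ch} for a
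related cascade from infinity.

Our second result concerns compact supports. In \cite{MU} the backscattering
kernel is restricted to a finite time interval and projected onto the range
of its linearization at $V=0.$ For odd $n$ this gives an entire Fredholm map
\begin{equation}
\cM:\dot H^{\frac{n+1}2}(B(\rho))\longrightarrow
\dot H^{\frac{n+1}2}(B(\rho)),
\label{i.2}\end{equation}
which is a local isomorphism at generic potentials. Melrose and Uhlmann ask
whether it is a global isomorphism, or a local isomorphism everywhere,
especially for $S=-\Id.$ Theorem~\ref{fold} in Section~\ref{s.fold} shows
that for $n=3$ and $S=-\Id$ it is neither, even on real radial potentials.
Double reflection is again the cause.

Generic uniqueness theorems for backscattering go back to Eskin and Ralston
\cite{ER1,ER2} and Stefanov \cite{St}. Rakesh and Uhlmann \cite{RU} proved
uniqueness for compactly supported potentials whose difference is angularly
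controlled. They raised the question of vanishing backscattering for compact
supports, and pointed out a gap in the uniqueness argument of \cite{Ra}.
Convex supports are recovered, under a sign condition, in \cite{HZ}. The
double scattering term is studied in \cite{BM} and \cite{Me}; the latter uses
radial examples to limit its smoothing. The earlier examples of invisibility
in several dimensions that we know of concern a single energy \cite{GN},
finitely many directions \cite{BCN}, or complex potentials and bounded
energies \cite{LM}.

We do not decide whether the complete backscattering data determine a
compactly supported potential. The pairs in Theorem~\ref{fold} agree only
after the projection. Nor do we know whether the exponent in \eqref{i.1} is
optimal, or whether the amplitude in Theorem~\ref{main} can be made
continuous at all non-zero momentum transfers.

\section{Scattering amplitude}

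Throughout, $n\ge3,$ $e_\xi(x)=e^{ix\cdot\xi},$
$\hat f(\xi)=\int e_{-\xi}f$ and $B(r)=\{|x|\le r\}.$ The free resolvent
$Q=(-\Delta-k^2-i0)^{-1}$ is convolution with
$G_k(x)=e^{ik|x|}\gamma_k(|x|).$ For $r\ge1,$ $\gamma_k(r)$ is a classical
symbol of order $-\frac{n-1}2,$ smooth in $k,$ with non-zero leading
coefficient. Locally uniformly in $k>0,$
\begin{gather}
|\partial_k^j\gamma_k(r)|\le C_j(r^{2-n}+r^{-\frac{n-1}2}),\quad r>0,
\label{1.1}\\
\|Q\|_{L^2(B(r))\to L^2(B(r'))}\le C(rr')^{\frac12},\quad r,r'\ge1.
\label{1.2}\end{gather}
The second estimate is that of Agmon and H\"ormander \cite{AH}.

For real $V\in\CIc(\bbR^n)$ and $k=|\xi|>0$ put
$u_V(\xi)=(\Id+QV)^{-1}e_\xi$ and $Q_V=(\Id+QV)^{-1}Q.$ The scattering
amplitude
\[
a_V(\xi',\xi)=\int e_{-\xi'}Vu_V(\xi)\,dx
\]
is continuous on $\cE=\{(\xi',\xi);|\xi'|=|\xi|>0\}.$ We call $q=\xi'-\xi$
the \emph{transfer} of $(\xi',\xi).$ The resolvent identity gives
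\begin{equation}
\begin{gathered}
a_{U+W}(\xi',\xi)=a_W(\xi',\xi)+\int u_W(-\xi')\,U\,u_{U+W}(\xi)\,dx,\\
(\Id+Q_WU)u_{U+W}=u_W.
\end{gathered}
\label{1.3}\end{equation}

A real potential is of short range if $|V|\le C\ang x^{-2s}$ for some
$s>\frac12.$ Then $\Id+QV$ is invertible on $\ang x^sL^2$ for every $k>0,$
and the scattering matrix is
\[
\mathcal S_V(k)=\Id-2\pi i\,\mathcal T_kV(\Id+QV)^{-1}\mathcal T_k^*.
\]
Here $\mathcal T_k:\ang x^{-s}L^2\to L^2(\bbS^{n-1})$ is the normalized
restriction of the Fourier transform to the sphere of radius $k$; see
\cite{Ag}, \cite{Ka}, \cite{Ya}. For compact support the kernel of
$\mathcal S_V(k)-\Id$ is $c_nk^{n-2}a_V(k\omega,k\theta).$ In general this
relation defines $a_V$ as a distribution.

By a \emph{cutoff} we mean a real $\chi\in\CIc(\bbR^n)$ equal to $1$ near
$0,$ and we write $\chi_r(x)=\chi(x/r).$ The formula above, used with a
slightly smaller $s,$ shows that
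\begin{equation}
\mathcal S_{\chi_rV}(k)\longrightarrow\mathcal S_V(k)
\text{ in operator norm as }r\to\infty.
\label{1.4}\end{equation}

Now fix an orthogonal $S$ with $\Id-S$ invertible and set
\[
N=2(\Id-S)^{-1},\quad\text{so that}\quad N+N^t=2\Id.
\]
The point $(S\xi,\xi)$ has transfer $q$ exactly when $\xi=-\frac12Nq.$
Denote this point by $\Gamma(q).$ The generalized backscattering data are
\[
b_V(q)=a_V(\Gamma(q)),\quad q\in\bbR^n\setminus0.
\]
Since $p\cdot Np=|p|^2$ for all $p,$
\begin{equation}
|\xi+p_1|^2-|\xi|^2=-p_1\cdot Np_2\quad\text{if }
\xi=-\tfrac12N(p_1+p_2).
\label{1.5}\end{equation}
Let $Z=\{0\}$ if $S=-\Id,$ and $Z=\ker(S+\Id)$ otherwise. In both cases $Z$
is a proper subspace which is invariant under $N.$

Fix an integer $m,$ large in terms of $n$ alone. For compact
$L\subset\bbR^n\setminus0$ we use the weak seminorm
\[
|f|_L=\sup\Big\{\Big|\int f\varphi\Big|;\ \varphi\in\CI,\
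\supp\varphi\subset L,\ \|\varphi\|_{\cC^m}\le1\Big\}.
\]

\section{Reflectors}

Let $q_0\notin Z,$ $\xi_0=-\frac12Nq_0$ and $k_0=|\xi_0|.$ A
\emph{splitting} of $q_0$ is a decomposition
\[
q_0=p_1+p_2,\quad p_1\cdot Np_2=0,
\]
in which neither $p_j$ is a multiple of $\zeta=\xi_0+p_1.$ By \eqref{1.5}
the vectors $\xi_0,$ $\zeta$ and $\zeta+p_2=S\xi_0$ all have length $k_0.$
Thus
\begin{equation}
2\zeta\cdot p_1=|p_1|^2,\qquad 2\zeta\cdot p_2=-|p_2|^2.
\label{2.1}\end{equation}
The two faces of the reflector will be centred at large multiples of
\[
x_1=Np_2,\quad x_2=N^tp_1,\qquad\text{for which}\quad
x_j\cdot p_j=0,\quad x_2-x_1=2\zeta.
\]
Let $E$ be the orthogonal projection onto $\{p_1,x_1\}^\perp$ and let
$\Lambda$ be a large constant. Near $x_1$ define
\[
\Phi_1(x)=|x_1|^2\frac{p_1\cdot x}{x_1\cdot x}
+\frac\Lambda2|x_1|^4\frac{|Ex|^2}{(x_1\cdot x)^2}.
\]
This is homogeneous of degree $0.$ At $x_1$ it has gradient $p_1$ and
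invertible Hessian
\[
A=-|x_1|^{-2}(p_1\otimes x_1+x_1\otimes p_1)+\Lambda E.
\]
So we may define a function $\Phi_2$ near $x_2,$ again homogeneous of degree
$0,$ by the first of the identities
\begin{equation}
\Phi_2(N^t\nabla\Phi_1(x))=-\Phi_1(x),\qquad
\nabla\Phi_2(N^t\nabla\Phi_1(x))=N^{-1}x.
\label{2.2}\end{equation}
The second follows from the first and Euler's relation
$\Phi_1''(x)x=-\nabla\Phi_1(x).$ At $x_2$ the gradient of $\Phi_2$ is $p_2$
and its Hessian is $(N^tAN)^{-1}.$

Let $O_j$ be a small ball about $x_j$ and let $\alpha_j\in\CIc(O_j)$ be
complex valued. The associated \emph{reflector} is the family of real
potentials
\begin{equation}
W_R(x)=2R^{-\frac{n+2}4}\operatorname{Re}\sum_{j=1,2}
\alpha_j(x/R)e^{iR\Phi_j(x/R)},\qquad R\ge1.
\label{2.3}\end{equation}
In this section and the next, the number of derivatives of the $\alpha_j$
that are used depends only on $n.$ So all estimates are uniform for
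$\alpha_j$ in bounded subsets of $\cC^m.$

One of the terms of second order in the Born series for $a_{W_R}$ is
\begin{gather*}
J_R(\xi',\xi)=-R^{2n-\frac{n+2}2}\iint
\alpha_1(x)\alpha_2(y)\gamma_k(R|y-x|)e^{iR\Psi}\,dx\,dy,\\
\Psi=\xi\cdot x+\Phi_1(x)+k|y-x|+\Phi_2(y)-\xi'\cdot y.
\end{gather*}

\begin{lem}\label{l.double} Fix $\Lambda$ large. Let $\cN$ be a sufficiently
small neighbourhood of $\Gamma(q_0)$ in $\cE,$ and then take the $O_j$
sufficiently small. Outside $\cN,$ $J_R=O(R^{-1})$ locally uniformly. On
$\cN,$
\begin{equation}
J_R=\int e^{iR\psi(t)}\alpha_1(x(t))\alpha_2(y(t))\beta(t)\,dt+O(R^{-1}).
\label{2.4}\end{equation}
Here $x,$ $y,$ the real function $\psi$ and the non-vanishing function
$\beta$ are smooth in $t$ near $0$ and in $(\xi',\xi),$ and are independent
of $R$ and the $\alpha_j.$ At $t=0$ and $\Gamma(q_0)$ we have
$(x,y)=(x_1,x_2).$ Moreover
\begin{equation}
\nabla\Phi_1(x(t))+\nabla\Phi_2(y(t))=\xi'-\xi,\qquad
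\psi\equiv0\text{ if }\xi'=S\xi.
\label{2.5}\end{equation}
\end{lem}

\begin{proof} With $d=(y-x)/|y-x|,$ the critical points of $\Psi$ are given
by
\begin{equation}
\xi+\nabla\Phi_1(x)=kd=\xi'-\nabla\Phi_2(y).
\label{2.6}\end{equation}
As $|\xi|=k,$ this forces $k=|\nabla\Phi_1|^2/(2d\cdot\nabla\Phi_1).$ So
$(\xi',\xi)$ is close to $\Gamma(q_0)$ when $(x,y)$ is close to
$(x_1,x_2).$ Integration by parts now gives the first statement.

Next consider the Hessian of $\Psi$ at $(x_1,x_2)$ and $\Gamma(q_0).$ Let
$(v_1,v_2)$ be a null vector and let $2w$ be the orthogonal projection of
$v_2-v_1$ onto $\zeta^\perp.$ Since $k_0/|x_2-x_1|=\frac12,$ we have
$v_1=A^{-1}w$ and $v_2=-N^tANw.$ Thus $w$ determines the null vector, and is
itself null for the quadratic form
\[
w\cdot(N^tAN+A^{-1}+2\Id)w=\Lambda|ENw|^2+O(|w|^2)\quad\text{on }\zeta^\perp.
\]
The error here is uniform in $\Lambda\ge1.$ The kernel of $EN$ is a plane
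containing $p_2,$ so by \eqref{2.1} it meets $\zeta^\perp$ in a line. For
large $\Lambda$ the form is therefore positive definite on a hyperplane of
$\zeta^\perp.$ Hence the Hessian has nullity at most one. Also $v_1\ne v_2$
for any non-zero null vector.

We now exhibit critical points. For $x$ near $x_1$ and $\tau$ near $1$ put
\[
P_1=\nabla\Phi_1(x),\quad y=\tau N^tP_1,\quad
P_2=\nabla\Phi_2(y)=\tau^{-1}N^{-1}x,\quad q=P_1+P_2,
\]
and let $(\xi',\xi)=\Gamma(q).$ By homogeneity $P_1\cdot NP_2=0,$ so
$|\xi+P_1|=|\xi|.$ Also $y-x=\tau(N^tP_1-NP_2)=2\tau(\xi+P_1).$ Thus
\eqref{2.6} holds, and at this point
\[
\Psi=\Phi_1(x)+\Phi_2(y)-P_1\cdot x-P_2\cdot y=0.
\]
The map $(x,\tau)\mapsto q$ is a submersion at $(x_1,1).$ Indeed, a unit
vector $z$ orthogonal to the range of its differential satisfies
$z\cdot p_2=0$ and $(A+(N^t)^{-1})z=0.$ Pairing the last equation with $x_1$
gives $z\cdot p_1=0,$ and the same equation gives $Ez=O(\Lambda^{-1}).$ So
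$z=\pm x_1/|x_1|+O(\Lambda^{-1}).$ For large $\Lambda$ this contradicts
$z\cdot p_2=0,$ since $x_1\cdot p_2=|p_2|^2.$

It follows that for each $q$ near $q_0$ the phase at $\Gamma(q)$ has a
curve of critical points, depending smoothly on $q,$ on which it vanishes.
In particular the nullity is exactly one. Choose a linear function $t$ of
$y-x-2\zeta$ whose differential does not annihilate the null vector. On each
level set of $t,$ $\Psi$ has a unique critical point $(x(t),y(t))$ near
$(x_1,x_2),$ and it is non-degenerate. The level sets are invariant under
simultaneous translation of $x$ and $y,$ which gives the first part of
\eqref{2.5}. When $\xi'=S\xi$ these points form the critical curve just
found, which gives the second part.

Finally, $J_R$ is $R^{n-\frac12}$ times an oscillatory integral whose
amplitude is classical of order $0$ in $R.$ Stationary phase
\cite[\S7.7]{Ho} on the level sets of $t,$ which have dimension $2n-1,$
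yields \eqref{2.4}.
\end{proof}

The same path can be traversed in reverse, so we set
\[
\tilde J_R(\xi',\xi)=J_R(\xi',\xi)+J_R(-\xi,-\xi').
\]
The two arguments have the same transfer. If $S=-\Id$ the two terms agree on
the range of $\Gamma.$ Otherwise $S^2\xi_0\ne\xi_0,$ because $q_0\notin Z,$
and we take $\cN$ so small that it contains no point $(-\xi,-S\xi).$ Thus,
locally uniformly on $\bbR^n\setminus0,$
\begin{equation}
\tilde J_R(\Gamma(q))\longrightarrow
F(q)=\iota\int\alpha_1(x(t))\alpha_2(y(t))\beta(t)\,dt,
\label{2.7}\end{equation}
where $\iota=2$ or $1$ in the two cases. By \eqref{2.5}, $F$ is continuous
and supported near $q_0.$ We call it the \emph{echo} of the reflector. If
each $\alpha_j$ is non-negative, positive at $x_j$ and supported close to
$x_j,$ then $F(q_0)\ne0.$

\section{Born series bounds}

The support of $W_R$ lies in a shell $R/C\le|x|\le CR.$ The Hessians of the
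$\Phi_j$ are invertible, so stationary phase gives
\begin{equation}
\|W_R\|_{L^\infty}\le CR^{-\frac{n+2}4},\qquad
\|W_R\|_{L^2}+\|\hat W_R\|_{L^\infty}\le CR^{\frac{n-2}4}.
\label{3.1}\end{equation}
By \eqref{1.2} the operator $QW_R$ has norm $O(R^{-\frac{n-2}4})$ on
$L^2(B(CR)).$ So the Born series converges for large $R,$ locally uniformly
in $k.$ The kernel $G_k$ is integrable on $B(1)$ and has $L^2$ norm
$O(R^{\frac12})$ on $B(2CR)\setminus B(1).$ By Young's inequality for the
first part and Plancherel's formula for the second,
\begin{equation}
\|Q(W_Re_\xi)\|_{L^2(B(CR))}\le CR^{\frac n4}.
\label{3.2}\end{equation}
Since $\nabla\Phi_j\ne0,$ one integration by parts and Hardy's inequality
also give
\begin{equation}
\Big|\int W_R|u|^2\Big|\le CR^{-\frac{n-2}4}\int|\nabla u|^2,\qquad
u\in\CIc(\bbR^n).
\label{3.3}\end{equation}

\begin{lem}\label{l.born} Let $K\subset\cE$ and $L\subset\bbR^n\setminus0$
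be compact. Suppose that no point of $K$ has transfer $\sigma p_j$ with
$\sigma$ an integer and $|\sigma|\le3.$ If the $O_j$ are small enough then,
for $0<c\le1$ and large $R,$
\[
a_{cW_R}=c^2\tilde J_R+E'+E'',
\]
where $|E'|\le Cc^4$ on $K\cup\Gamma(L)$ and
$\sup_K|E''|+|E''\circ\Gamma|_L\le CR^{-1}.$
\end{lem}

\begin{proof} Let $E'$ be the sum of the terms of order at least four. Use
\eqref{3.2} at both ends of each term, and \eqref{1.2}, \eqref{3.1} in
between. This gives
\[
|E'|\le Cc^4R^{\frac n2}R^{-\frac{n+2}2}R=Cc^4.
\]
Apart from bounded factors, a term of order $l\le3$ is a finite sum of
integrals
\begin{gather*}
R^{ln-l\frac{n+2}4}\int e^{iR\Theta}\prod_{i=1}^l\tilde\alpha_i(z_i)
\prod_{i=1}^{l-1}\gamma_k(R|z_{i+1}-z_i|)\,dz,\\
\Theta=\xi\cdot z_1+\sum_i\sigma_i\Phi_{j_i}(z_i)
+k\sum_i|z_{i+1}-z_i|-\xi'\cdot z_l.
\end{gather*}
Here $j_i\in\{1,2\},$ $\sigma_i=\pm1,$ and $\tilde\alpha_i$ is
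$\alpha_{j_i}$ or its conjugate.

Call a maximal run of consecutive indices with the same $j_i$ a
\emph{cluster}, and call the sum of its $\sigma_i$ its \emph{charge}.
Translating all points of one cluster together does not change the singular
factors, which are integrable by \eqref{1.1}. We may therefore integrate by
parts along such translations. When we pair with a test function on the set
$\xi'=S\xi$ we may also integrate by parts in $\xi.$ So an integral is
$O(R^{-1})$ on $K$ if the translation derivatives of $\Theta$ have no common
zero there. It is $O(R^{-1})$ in $|\cdot|_L$ if these derivatives and
$\nabla_\xi\Theta$ have no common zero over $\Gamma(L).$ By compactness, and
since the $O_j$ may be shrunk, it suffices to check this at $z_i=x_{j_i}.$

At that point the translation derivative for a cluster of type $j$ and
charge $\sigma$ vanishes if and only if
\begin{equation}
\zeta_{\rm out}=\zeta_{\rm in}+\sigma p_j.
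\label{3.4}\end{equation}
The wave vector entering the first cluster is $\xi$ and that leaving the
last is $\xi'.$ Between clusters it is $k\zeta/k_0$ from type $1$ to type
$2,$ and $-k\zeta/k_0$ from type $2$ to type $1.$ If $\lambda$ is the total
length of the path, the condition $\nabla_\xi\Theta=0$ reads
\begin{equation}
x_{j_1}-S^tx_{j_l}+\lambda\xi/k=0.
\label{3.5}\end{equation}
There are four cases.

\emph{One cluster.} Then \eqref{3.4} says that the transfer is
$\sigma p_j,$ which does not occur on $K.$ The left side of \eqref{3.5} is
$(\Id-S^t)x_j\ne0.$

\emph{Two clusters, one of charge zero.} The transfer must be $\pm p_1$ or
$\pm p_2,$ which again does not occur on $K.$ By \eqref{3.4}, either
$\lambda\xi/k$ or $\lambda S\xi/k$ equals $x_{j_l}-x_{j_1}.$ The left side
of \eqref{3.5} is then $(\Id-S^t)x_{j_l}$ or $(\Id-S^t)x_{j_1},$
respectively, and is not zero.

\emph{Two clusters, both of non-zero charge.} All wave vectors have length
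$k.$ So \eqref{3.4} and \eqref{2.1} force both charges to equal $k/k_0.$
For $l=3$ this is impossible by parity. For $l=2$ both charges must be $1,$
and these two integrals make up $c^2\tilde J_R.$

\emph{Three clusters.} For the middle cluster \eqref{3.4} would make $p_j$ a
multiple of $\zeta.$ This is excluded by the definition of a splitting.
\end{proof}

A reflector does not interact with a fixed potential in the limit. The
reason is that rays from the origin are tangent to the level sets of the
$\Phi_j,$ and so are not reflected.

\begin{lem}\label{l.dec} For fixed real $U\in\CIc(\bbR^n)$ and $0<c\le1,$
\[
a_{U+cW_R}-a_U-a_{cW_R}\longrightarrow0\quad\text{as }R\to\infty,
\]
locally uniformly on $\cE.$
\end{lem}

\begin{proof} Write $W=cW_R$ and let $B$ be a ball containing $\supp U.$ By
\eqref{1.3} it suffices to show that $Q_W\to Q$ in norm on $L^2(B)$ and that
$u_W(\xi)\to e_\xi$ uniformly on $B.$ By \eqref{1.2} the operator
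$Q_W-Q=-QW(\Id+QW)^{-1}Q$ has norm $O(R^{1-\frac{n+2}4})$ on $L^2(B),$
which proves the first assertion.

For $y\in B$ let $f=G_k(\cdot-y)W.$ Then $\|f\|_{L^2}\le CR^{-\frac n4}$ and
\begin{equation}
u_W(\xi)(y)-e_\xi(y)=-\hat f(-\xi)+\int(Qf)\,Wu_W(\xi)\,dx.
\label{3.6}\end{equation}
After rescaling, $\hat f(\eta)$ is a sum of oscillatory integrals with
phases $k|x|\pm\Phi_j(x)-\eta\cdot x.$ Since $x\cdot\nabla\Phi_j=0,$
\[
\big|\,kx/|x|\pm\nabla\Phi_j\big|^2=k^2+|\nabla\Phi_j|^2.
\]
So, for some $\delta>0,$ $\hat f$ and $\nabla\hat f$ are $O(R^{-2n})$ in
$|\eta|\le k+\delta.$ Split $f$ by a smooth cutoff in $\eta$ which is
supported in this ball and equals $1$ for $|\eta|\le k+\delta/2.$ The inner
part contributes $O(R^{1-2n})$ to $Qf,$ pointwise on $B(CR).$ On the outer
part $Q$ is a bounded Fourier multiplier. Hence
$\|Qf\|_{L^2(B(CR))}\le CR^{-\frac n4}.$ By \eqref{3.1} and \eqref{3.2},
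$\|Wu_W\|_{L^2}\le CR^{\frac{n-2}4}.$ Thus \eqref{3.6} is
$O(R^{-\frac12}).$
\end{proof}

\section{Prescribed backscattering}\label{s.main}

For $e\in\bbR^n\setminus0$ let
\[
\Sigma_e=\bbR e\cup(N^te)^\perp\cup Z.
\]
For true backscattering this is a line together with its orthogonal
hyperplane.

\begin{theo}[Main Result]\label{main} Let $n\ge3,$ let $S$ be orthogonal
with $\Id-S$ invertible, and let $\Sigma=\Sigma_{(1,0,\dots,0)}.$ Suppose
that $U\in\CIc(\bbR^n)$ is real, $g:\bbR^n\setminus0\to\mathbb C$ is
continuous and $\epsilon,\rho>0.$ There is a real $W\in\CI(\bbR^n),$
vanishing on $B(\rho),$ with
\begin{gather*}
|W|\le\epsilon|x|^{-\frac{n+2}4},\qquad
\partial^\mu W=o(|x|^{-\frac{n+2}4})\text{ for every multi-index }\mu,\\
\Big|\int W|u|^2\Big|\le\epsilon\int|\nabla u|^2\quad
\forall\ u\in\CIc(\bbR^n),
\end{gather*}
such that $V=U+W$ has the following properties as $r\to\infty,$ for every
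cutoff $\chi.$
\begin{enumerate}
\item $a_{\chi_rV}$ converges locally uniformly on the part of $\cE$ with
transfer outside $\Sigma.$
\item $b_{\chi_rV}(q)\to g(q)$ for every $q\notin Z.$
\item $b_{\chi_rV}\to g$ as distributions on $\bbR^n\setminus0.$
\end{enumerate}
In particular, by \eqref{1.4}, the amplitude $a_V$ is continuous wherever
the transfer lies outside $\Sigma,$ and $b_V=g$ on $\bbR^n\setminus\Sigma.$
\end{theo}

Taking $g=0,$ $\epsilon<1$ and $U\ge0$ small but not zero gives the
following.

\begin{cor} For each $n\ge3$ there are real smooth potentials $V\ne0,$ with
$\sup\ang x^{\frac{n+2}4}|V|$ arbitrarily small and $-\Delta+V\ge0,$ such
that for every cutoff $\chi$
\[
\lim_{r\to\infty}a_{\chi_rV}(-k\theta,k\theta)=0\qquad
\forall\ k>0,\ \theta\in\bbS^{n-1}.
\]
The limit also vanishes in the sense of distributions.
\end{cor}

The proof of the theorem is an iteration, and we first describe one stage.
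Call a closed null set $\Sigma\supset Z$ \emph{admissible} if every
$q\notin\Sigma$ can be written as $p_1+p_2$ with
\begin{equation}
p_j\ne0,\quad p_1\cdot Np_2=0,\quad
\sigma p_j\in\Sigma\text{ for all integers }|\sigma|\le3.
\label{4.1}\end{equation}
Each $\Sigma_e$ is admissible, since $e\cdot N^te\ne0$ and hence
$\bbR^n=\bbR e\oplus(N^te)^\perp.$ For $\nu\in\mathbb N$ let $\cX_\nu$ be
the set of cutoffs which equal $1$ on $B(1/\nu),$ are supported in $B(\nu)$
and have $\cC^m$ norm at most $\nu.$

\begin{prop}\label{p.stage} Let $\Sigma$ be admissible, let $K\subset\cE$ be
compact with transfers outside $\Sigma,$ and let $L\subset\bbR^n\setminus0$
be compact. There is a constant $C=C(\Sigma,K,L)$ with the following
property. Given a real $U\in\CIc(\bbR^n),$ a continuous $f$ with compact
support in $\bbR^n\setminus\Sigma,$ $\nu\in\mathbb N$ and $\epsilon,\rho>0,$
there is a real $W\in\CIc(\bbR^n\setminus B(\rho))$ such that
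\begin{gather}
|\partial^\mu W|\le\epsilon|x|^{-\frac{n+2}4}\text{ for }|\mu|\le\nu,\qquad
\Big|\int W|u|^2\Big|\le\epsilon\int|\nabla u|^2,
\label{4.2}\\
\sup_{\Gamma^{-1}(K)}|b_{U+W}-b_U-f|+|b_{U+W}-b_U-f|_L\le\epsilon.
\label{4.3}\end{gather}
Moreover, for all $\chi\in\cX_\nu$ and $r>0,$
\begin{gather}
|a_{U+\chi_rW}-a_U|\le C|f(\xi'-\xi)|+\epsilon\quad\text{on }K,
\label{4.4}\\
\min_{0\le\tau\le1}|b_{U+\chi_rW}-b_U-\tau f|_L\le\epsilon.
\label{4.5}\end{gather}
\end{prop}

\begin{proof} Decompose each $q_0\notin\Sigma$ as in \eqref{4.1}. If
necessary, move $\zeta=\xi_0+p_1$ slightly on its sphere, so that it differs
from $\pm\xi_0$ and $\pm S\xi_0.$ This gives a splitting to which
Lemma~\ref{l.born} applies, and hence a reflector whose echo does not vanish
at $q_0.$ Choose a locally finite partition of unity $\varphi_i$ on
$\bbR^n\setminus\Sigma$ such that $\varphi_i$ has compact support in the
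set where the echo $F_i$ of one of these reflectors is non-zero. These
choices depend only on $\Sigma,$ $K$ and $L.$

Put $h_i=\varphi_if/F_i.$ Only finitely many $h_i$ are non-zero. Fix such an
$i,$ and let $\alpha_j,$ $\Phi_j$ belong to the $i$th reflector. Take fine
finite smooth partitions of unity $\{\omega_a\}$ on $\supp\alpha_1$ and
$\{\omega'_b\}$ on $\supp\alpha_2.$ Let $h_{ab}$ be a value of
$h_i(\nabla\Phi_1(x)+\nabla\Phi_2(y))$ on
$\supp\omega_a\times\supp\omega'_b,$ and consider the reflectors with
amplitudes $(h_{ab}\omega_a\alpha_1,\omega'_b\alpha_2).$ By \eqref{2.5} and
\eqref{2.7}, the sum of their echoes tends uniformly to $h_iF_i=\varphi_if$
as the partitions are refined. For the same reason, the sum over $a,b$ of
the integrals of the absolute values of the integrands in \eqref{2.4} is at
most $C_i|h_i(\xi'-\xi)|+o(1).$ Here $C_i$ is independent of $f.$

So for any $\epsilon'>0$ there is a finite list of reflectors $W^{(l)},$
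$1\le l\le M,$ with echoes $F^{(l)},$ and there are bounded functions
$D^{(l)}\ge0$ on $K,$ such that
\begin{equation}
\begin{gathered}
\sup\Big|\sum_lF^{(l)}-f\Big|\le\epsilon',\\
|\tilde J_R^{(l)}|\le D^{(l)}+O(R^{-1}),\quad
\sum_lD^{(l)}\le C|f(\xi'-\xi)|+\epsilon'\quad\text{on }K.
\end{gathered}
\label{4.6}\end{equation}
The constant $C$ is the maximum of $2\sum_iC_i\varphi_i/|F_i|$ over the
transfers of $K.$

Now run through this list $P$ times. At each step add the potential
$P^{-\frac12}W^{(l)}_R,$ with $R$ chosen very large in terms of $U$ and of
everything added before. Let $W$ be the sum of these $MP$ terms. We require
their supports to lie in shells outside $B(\rho),$ with each inner radius
more than $\nu^2$ times the preceding outer radius.

Apply Lemma~\ref{l.born}, and Lemma~\ref{l.dec} with $U$ replaced by the
potential built so far. One step changes $a$ on $K$ by at most
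$D^{(l)}/P+C'/P^2.$ It changes $b$ by $F^{(l)}/P,$ up to an error $C'/P^2$
in the two seminorms in \eqref{4.3}. The constant $C'$ depends on the list
but not on $P,$ since the errors which tend to zero with $R$ can be made
smaller than $P^{-2}.$ The total error is at most $C'M/P.$ With $\epsilon'$
small and then $P$ large, this proves \eqref{4.3}. It also proves
\eqref{4.4} and \eqref{4.5}, with $\epsilon/2$ in place of $\epsilon,$ for
every partial sum of $W.$ Indeed, after $p$ complete passes and part of
another, the accumulated echo is $(p/P)\sum_lF^{(l)}+O(1/P).$

By the separation of the shells, $\chi_rW$ is a partial sum plus at most one
term $P^{-\frac12}\chi_rW^{(l)}_R.$ The potential $\chi_rW^{(l)}_R$ is of
the form \eqref{2.3} with amplitudes $\chi(Rx/r)\alpha_j(x).$ These vanish
unless $R/r$ is bounded, so they stay in a bounded subset of $\cC^m.$ By the
uniformity in Lemmas~\ref{l.double}--\ref{l.dec}, this last term contributes
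$O(1/P)$ to \eqref{4.4} and \eqref{4.5}.

The supports are disjoint, so the first part of \eqref{4.2} holds for large
$P.$ The second follows from \eqref{3.3} when the radii are large.
\end{proof}

\section{Proof of the main result}

We vary the admissible set from stage to stage, so that no transfer outside
$Z$ is exceptional infinitely often. Let $e(t)=(1,t,\dots,t^{n-1})$ and put
\begin{gather*}
\Sigma_j=\Sigma_{e(1/j)},\qquad
D_j=\{q;\ |q|\le j,\ \dist(q,\Sigma_j)\ge2^{-j}\},\\
K_j=\{(\xi',\xi)\in\cE;\ \xi'-\xi\in D_j,\ |\xi|\le j\|N\|\},\qquad
L_j=\{1/j\le|q|\le j\}.
\end{gather*}
Then $K_j$ is compact and $\Gamma^{-1}(K_j)=D_j.$ A compact subset of
$\bbR^n\setminus\Sigma$ lies in $D_j$ for all large $j.$ The same is true of
each single point $q\notin Z.$ Indeed $e(t)\cdot Nq$ and $|q\wedge e(t)|^2$
are non-zero polynomials in $t,$ so for large $j$ the distance from $q$ to
$\Sigma_j$ is bounded below by a power of $1/j.$

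Let $C_j=C(\Sigma_j,K_j,L_j).$ These constants are known before the
construction starts. We may assume $\epsilon\le1,$ and we choose
$\epsilon_j>0$ with
\[
\epsilon_j\le2^{-j}\epsilon,\qquad C_{j+1}\epsilon_j\le2^{-j}.
\]
Put $V_0=U.$ Suppose that $V_{j-1}$ has been constructed, with support in
$B(\rho_{j-1}),$ where $\rho_{j-1}\ge\rho+j$ and the radii increase with
$j.$ Since $\Sigma_j$ is closed and null, there is a continuous
$0\le\vartheta_j\le1,$ with compact support in $\bbR^n\setminus\Sigma_j$ and
equal to $1$ on $D_j,$ such that
\[
\int_{L_j}(1-\vartheta_j)|g-b_{V_{j-1}}|\,dq\le\epsilon_j.
\]
Apply Proposition~\ref{p.stage} for $(\Sigma_j,K_j,L_j)$ to the potential
$V_{j-1}$ and the function $f_j=\vartheta_j(g-b_{V_{j-1}}),$ with $\nu=j,$
accuracy $\epsilon_j$ and radius $j^2\rho_{j-1}.$ Call the result $W_j$ and
set $V_j=V_{j-1}+W_j.$ By \eqref{4.3},
\begin{equation}
\sup_{D_j}|b_{V_j}-g|\le\epsilon_j,\qquad|b_{V_j}-g|_{L_j}\le2\epsilon_j.
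\label{5.1}\end{equation}
The supports of the $W_j$ are disjoint and tend to infinity. So
$W=\sum_jW_j$ is smooth, and \eqref{4.2} gives the bounds stated in the
theorem.

Let $\chi$ be any cutoff. It belongs to $\cX_j$ for all large $j.$ By the
spacing of the supports, for large $r$ we have
\[
\chi_rV=V_{j-1}+\chi_rW_j,\quad\text{where }j=j(r)\to\infty.
\]
By \eqref{5.1}, $|f_j|\le\epsilon_{j-1}$ on $D_{j-1}.$ So at the points of
$K_j$ with transfer in $D_{j-1},$ \eqref{4.4} gives
\begin{equation}
|a_{V_{j-1}+\chi_rW_j}-a_{V_{j-1}}|\le
C_j\epsilon_{j-1}+\epsilon_j\le2^{2-j}\quad\forall\ r>0.
\label{5.2}\end{equation}
This includes the same bound for $a_{V_j}-a_{V_{j-1}}.$ The bound is
summable, which proves (1). If $q\notin Z$ then $q\in D_{j-1}\cap D_j$ for
large $j,$ and (2) follows from \eqref{5.1} and \eqref{5.2}. Finally, by
\eqref{4.5} and the choice of $\vartheta_j,$ there is $\tau\in[0,1]$ with
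\[
\big|b_{\chi_rV}-g-(1-\tau)(b_{V_{j-1}}-g)\big|_{L_j}\le2\epsilon_j.
\]
Together with \eqref{5.1} this proves (3), and hence Theorem~\ref{main}.
\qed

\medskip
For true backscattering the exceptional directions in (1) can be traded for
exceptional energies. Let $\mathfrak C$ be the union of the dilates of the
ternary Cantor set by all powers of $3.$ This is a closed null set with
$9\mathfrak C=\mathfrak C$ and $\mathfrak C+\mathfrak C=[0,\infty).$ For
$S=-\Id$ we have $N=\Id,$ so
\[
\Sigma'=\{q;\ |q|^2\in\mathfrak C\cup4\mathfrak C\}
\]
is admissible by Pythagoras' theorem. The same proof with
$\Sigma_j=\Sigma'$ gives a potential satisfying (3), and satisfying (1) and
(2) outside $\Sigma'.$ For every $k$ outside a closed null set, its
amplitude is continuous near the whole antidiagonal $\omega=-\theta$ and
takes the prescribed values there.

\section{Singular points of the modified transform}\label{s.fold}

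In this section $n=3$ and $S=-\Id,$ and the notation is independent of
Sections 2--5. We first recall the map \eqref{i.2}. Let
$\mathsf a_V(s,\theta)$ be the distribution, vanishing for $s<-2\rho,$ whose
Fourier--Laplace transform $\int e^{iks}\mathsf a_V\,ds$ is the
backscattering amplitude. The backscattering kernel is a constant multiple
of $\partial_s\mathsf a_V.$ It is restricted to $|s|\le2\rho$ and projected
orthogonally, in $H^2([-2\rho,2\rho]\times\bbS^2),$ onto the range of its
linearization at $0.$ Applying the inverse of that linearization gives
$\cM(V).$ Any of the usual Sobolev norms may be used. We need only that it
is rotation invariant, and that on functions of $s$ its square is
$\int(c_0|f|^2+c_1|f'|^2+c_2|f''|^2)\,ds$ with constant $c_i.$ By the main
theorem of \cite{MU}, $\cM$ is entire and $\cM-\Id$ is a compact map.

\begin{theo}\label{fold} For every $\rho>0$ there is a real radial
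$V\in\CIc(\{|x|<\rho\})$ such that every neighbourhood of $V$ in
$\dot H^2(B(\rho))$ contains two different real radial potentials with the
same image under $\cM.$ In particular the differential of $\cM$ at $V$ has a
non-trivial kernel.
\end{theo}

We assume that the theorem is false. This will give a bound in total
variation which double reflection violates. By scaling we take $\rho=1,$
which changes only the $c_i.$ The letter $\rho$ is then free for other use.

\subsection*{Reduction to one variable}
Identify a radial function $V$ with the odd function $v(z)=zV(|z|).$ The
radial part of $\dot H^2(B(1))$ becomes the space $X_0$ of odd elements of
$H^2_0(-1,1).$ For radial $V,$ $\mathsf a_V$ is independent of $\theta.$ Let
$\beta_V(z)$ be the odd part of
$-\pi^{-1}\partial_z[\mathsf a_V(2z)].$ Its term linear in $V$ is $v.$ The
orthogonal projection commutes with rotations and annihilates even functions
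of $s.$ Therefore
\[
\cM(V)=\Pi\beta_V,\qquad\Pi w=w-w(1)w_0-w'(1)w_1.
\]
Here $w_0,w_1$ span the orthogonal complement of $X_0$ among odd $H^2$
functions, and their Cauchy data at $1$ are $(1,0)$ and $(0,1).$ They solve
an ordinary differential equation with constant coefficients. So
$g_j(x)=w_j(|x|)/|x|$ is an entire function of $|x|^2.$

Write the differential of $V\mapsto\beta_V$ as $f\mapsto z(f+T_Vf).$ For
smooth $V$ the differential of $\mathsf a_V(2z,\theta)$ is
\[
\tfrac12\int_{x\cdot\theta=z}f+\int_{x\cdot\theta\le z}
\kappa(x,\theta,z)f(x)\,dx,
\]
where $\kappa$ is smooth and is built from the scattered plane waves
\cite[Proposition 1]{RU}; it depends smoothly on $V.$ A smoothly weighted
Radon transform on $\bbR^3$ gains one derivative. So $T_V$ maps compactly
supported radial $H^s$ functions continuously into $H^{s+1}_{\rm loc}.$

We also need a bound which is uniform for rough potentials. Let $\cF_\sigma$
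be the space of radial distributions with
$\|f\|_{(\sigma)}=\sup\ang p^\sigma|\hat f(p)|<\infty.$ Fix a small
$0<\delta<\frac18.$ The next estimate is of the kind used in \cite{ER1}.

\begin{lem}\label{l.four} Let $V$ be smooth, radial and complex valued with
$\|V\|_{(1+\delta)}$ small. If $V$ and $f\in\cF_2$ are supported in $B(2),$
the Born series for $T_Vf$ converges in $\cF_{2+\delta/2}$ and
\[
\|T_Vf\|_{(2+\delta/2)}\le C\|V\|_{(1+\delta)}\|f\|_{(2)}.
\]
\end{lem}

\begin{proof} Let $\xi=k\theta$ with $k\in\bbR,$ and let $u=e_\xi+u'$ be the
solution formed with $G_k=e^{ik|x|}/4\pi|x|.$ Term by term in the Born
series, $\widehat{T_Vf}(2\xi)$ is the even part in $k$ of
$\int f(2e_\xi u'+u'^2).$ We may replace $G_k$ by its product $G$ with a
radial cutoff equal to $1$ on $B(4).$ Writing $\hat G$ as a sine transform
shows that $\ang\eta\hat G(\eta)$ and $(|\eta|^2-k^2)\hat G(\eta)$ are
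bounded. Hence
\[
|\hat G(\eta)|\le C\ang{|\eta|+|k|}^{-1}\ang{|\eta|-|k|}^{-1}.
\]
In polar coordinates one finds that the integral of $|\hat G|$ over any ball
of radius $t\ge2$ is at most $Ct^2(t+|k|)^{-1}\log t.$ Summing dyadically,
\begin{equation}
\sup_p\int\ang{\eta-p}^{-\sigma}|\hat G(\eta)|\,d\eta\le
C\ang k^{1-\sigma}\log^2(2+|k|),\qquad1<\sigma\le2.
\label{6.1}\end{equation}
One of $|\eta-\eta'|$ and $|\eta'-\xi|$ is at least $\frac12|\eta-\xi|.$ So
\eqref{6.1} shows that the Born series for $u'$ converges geometrically,
with
\[
|\hat u'(\eta)|\le
C\|V\|_{(1+\delta)}|\hat G(\eta)|\ang{\eta-\xi}^{-1-\delta}.
\]
It remains to integrate
\[
\ang{\eta+\xi}^{-2}|\hat u'(\eta)|\quad\text{and}\quad
\ang{\eta+\eta'}^{-2}|\hat u'(\eta)||\hat u'(\eta')|.
\]
After inserting the bound for $\hat u',$ one of the brackets in each product
is at least $c\ang k.$ Take that bracket out and apply \eqref{6.1} to the
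others. The result is $O(\ang k^{-2-\delta}\log^4(2+|k|)).$
\end{proof}

If $f\in\cF_{2+\delta/2},$ the one-dimensional Fourier transform of
$zf(|z|)$ is $O(\ang p^{-1-\delta/2}).$ So $zf$ is bounded and continuous.
Convolution with $O(\ang p^{-1})$ shows that multiplication by the
characteristic function $1_\rho$ of $B(\rho)$ is bounded from
$\cF_{2+\delta/2}$ to $\cF_2.$

\subsection*{A bound in total variation}
Fix $r_*<1,$ to be specified below, and a compact interval
$I\subset(r_*,2)$ with $1$ in its interior. Consider smooth radial $V$
supported in $B(r_*)$ with $\|V\|_{(1+\delta)}\le\nu_0,$ where $\nu_0$ is
small. For $\rho\in I$ put $g_j^\rho(x)=g_j(x/\rho)$ and
\[
y_j=(\Id+1_\rho T_V)^{-1}(1_\rho g_j^\rho),\qquad
h(V,\rho)=\frac{y_1(\rho)}{y_0(\rho)},\qquad y=y_1-hy_0.
\]
The inverse is taken in $\cF_2,$ and values at $\rho$ are limits from inside
the ball. By Lemma~\ref{l.four}, $|y_0(\rho)-1|\le\frac12.$ So $h$ is
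bounded and holomorphic in $V.$

\begin{lem}\label{l.bv} If Theorem~\ref{fold} is false then, for real $V$ as
above, the total variation of $h(V,\cdot)$ on $I$ is bounded independently
of $V.$
\end{lem}

\begin{proof} First let $\rho=1.$ We work with real functions. Let
$X=X_0\oplus\bbR w_1,$ the space of odd $H^2$ functions on $(-1,1)$ which
vanish at $1.$ Extended by zero they lie in $H^{5/4}.$ So $T=T_V,$ regarded
as acting on odd functions, is compact from $X$ to $H^2(-1,1).$ Put
$\Pi_0w=w-w(1)w_0.$

An element of the kernel of $\Id+\Pi_0T$ on $X$ is a multiple of $zy_0$
which vanishes at $1,$ so it is zero. The same holds for $tV,$ $0\le t\le1.$
Hence $\Id+\Pi_0T$ is invertible and has Leray--Schauder degree $1.$ The
solution of $(\Id+\Pi_0T)w=w_1$ is $w=zy,$ and
\[
\Id+\Pi T=(\Id+\Pi_0T)(\Id-w\otimes\lambda),\qquad\lambda(f)=(Tf)'(1).
\]
The last factor has determinant $1-\lambda(w)=w'(1).$ Since $\Pi T$ maps $X$
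into $X_0,$ the differential $\cM'(V)$ on $X_0$ has degree $-1$ if
$w'(1)<0.$ But by assumption $\cM$ is locally injective on $X_0$ at each
point $tV.$ So its local degree is constant on this segment, and it equals
$1$ at $0.$ Therefore $w'(1)\ge0.$

For general $\rho$ apply this to $\rho^2V(\rho x).$ We obtain $w^\rho\in X,$
smooth in $\rho,$ with $(w^\rho)'(1)\ge0$ and $zy(z)=\rho w^\rho(z/\rho).$
So $h$ is smooth in $\rho,$ and $y$ is differentiable in $\rho$ with values
in $L^2.$ Denote the derivative in $\rho$ by a dot. Then
$z\dot y\in H^1(-\rho,\rho),$ so $\dot y\in\cF_2,$ and
\[
\rho\,\dot y(\rho)=-(w^\rho)'(1)\le0.
\]
Differentiate the equation $y+T_Vy=g_1^\rho-hg_0^\rho,$ which holds in
$|x|<\rho.$ This gives
\[
\dot y+\dot h\,y_0=(\Id+1_\rho T_V)^{-1}
\big(1_\rho(\dot g_1^\rho-h\dot g_0^\rho)\big).
\]
By Lemma~\ref{l.four} the value of the right side at $\rho$ is bounded
uniformly in $V.$ Thus $\dot h\ge-C.$ As $h$ is bounded, so is its total
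variation.
\end{proof}

Fix $\psi\in\CIc(I)$ and for large $\mu$ put
\[
H(V)=\int\psi(\rho)e^{-i\mu\rho^2}\rho\,h(V,\rho)\,d\rho.
\]
Let $V$ be real with norm $\nu_0.$ Then $H(tV)$ is holomorphic and bounded
in $|t|<1.$ By Lemma~\ref{l.bv} it is $O(\mu^{-1})$ for real $t.$ By the two
constants theorem it is $O(\mu^{-3/4})$ on a fixed small disc about $t=0.$
Let $H_2(V_1,V_2)$ be the part of $H(V_1+V_2)$ which is bilinear in
$(V_1,V_2).$ Cauchy's estimate, polarization and splitting into real and
imaginary parts give
\begin{equation}
|H_2(V_1,V_2)|\le C\mu^{-\frac34}\|V_1\|_{(1+\delta)}\|V_2\|_{(1+\delta)}
\label{6.2}\end{equation}
for all complex smooth radial $V_i$ supported in $B(r_*).$ It remains to
contradict \eqref{6.2}.

\subsection*{The double reflection}
The bilinear part of $\mathsf a_{V_1+V_2}(s)$ is
\begin{equation}
-2\iint\frac{V_1(x)V_2(x')}{4\pi|x-x'|}\,\delta_0(s-\phi)\,dx\,dx',\qquad
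\phi=\theta\cdot(x+x')+|x-x'|,
\label{6.3}\end{equation}
where $\delta_0$ is the Dirac measure. Put $r=|x|,$ $r'=|x'|$ and
$\ell^2=r^2+r'^2.$ Write $|x\mp x'|=\ell(\cos\vartheta\pm\sin\vartheta),$
where $|\vartheta|\le\vartheta_0=\arcsin(\min(r,r')/\ell).$ Averaging over
$\theta$ turns \eqref{6.3} into
\begin{equation}
-2\pi\iint v_1(r)v_2(r')\operatorname{meas}
\{|\vartheta|\le\vartheta_0;\ 2\ell\sin\vartheta<s<2\ell\cos\vartheta\}
\,dr\,dr'.
\label{6.4}\end{equation}
Differentiating and taking the odd part, we find that the part $T^1_V$ of
$T_V$ linear in $V$ is given, for $z>0,$ by
\begin{equation}
\begin{aligned}
zT_V^1f(z)&=-2\int_0^z\!\!\int_0^zv(r)\,r'f(r')\,(\ell^2-z^2)_+^{-\frac12}
\,dr'\,dr\\
&=-2\int_0^zv(r)\int_0^rf\big((z^2-r^2+t^2)^{\frac12}\big)\,dt\,dr.
\end{aligned}
\label{6.5}\end{equation}

Take $0<r_1<r_2<r_*$ with $r_1^2+r_2^2=1.$ Take non-negative bump functions
$\psi_i$ near $r_i$ and $\psi$ near $1,$ positive at these points. Set
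\[
v_i(r)=\mu^{\frac12-\delta}\psi_i(r)e^{i\mu r^2},\qquad r>0.
\]
By stationary phase $\|V_i\|_{(1+\delta)}\le C.$ By \eqref{6.5},
$T^1_{V_i}(1_\rho g_j^\rho)(\rho)=O(\mu^{-\infty}).$ Write
$g=1_\rho g_1^\rho,$ and let $T^2$ be the bilinear part of $T_{V_1+V_2}.$
Up to $O(\mu^{-\infty}),$ the bilinear part of $\rho h$ is then
\begin{equation}
\rho\,\big(T^1_{V_2}T^1_{V_1}g+T^1_{V_1}T^1_{V_2}g-T^2g\big)(\rho).
\label{6.6}\end{equation}
The intermediate factors $1_\rho$ have no effect, again by \eqref{6.5}.

Put $D=r^2+r'^2-\rho^2.$ We express the terms of \eqref{6.6} as
\begin{equation}
\iint v_1(r)v_2(r')\big(c\,D_+^{\frac12}+c'\big)\,dr\,dr'
\label{6.7}\end{equation}
with $c$ and $c'$ smooth in $(r,r',\rho),$ and compute $c$ on $D=0.$ By
\eqref{6.5} the kernel of the first term is
\[
4\int_r^\rho(z^2+r'^2-\rho^2)_+^{-\frac12}
\int_0^rg\big((z^2-r^2+t^2)^{\frac12}\big)\,dt\,dz.
\]
Take $z^2+r'^2-\rho^2$ as the variable of integration. This gives
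\eqref{6.7} with $c=-4\bar g(r)$ on $D=0,$ where
$\bar g(r)=r^{-1}\int_0^rg(t)\,dt.$ The second term similarly has
$c=-4\bar g(r').$

For the third term we must allow for the corner of $g$ at $|x|=\rho.$ Using
a smooth cutoff in $(1-|x|/\rho)/\varepsilon,$ write $g=g^\flat+g^\sharp.$
Here $g^\flat\in\CIc,$ and $g^\sharp$ is supported within distance
$O(\varepsilon)$ of the sphere. We take $\varepsilon=\mu^{-3\delta}.$ Since
$g(\rho)=0,$ the total variations of $zg^\sharp$ and $z\dot g^\sharp$ are
$O(\varepsilon)$ and $O(1).$ The same bounds hold for the norms of
$g^\sharp$ and $\dot g^\sharp$ in $\cF_2.$ By Lemma~\ref{l.four} and
Cauchy's estimate,
\[
zT^2g^\sharp(z)=\int e^{ipz}\omega(\rho,p)\,dp,\qquad
|\omega|+\varepsilon|\partial_\rho\omega|\le C\varepsilon\ang p^{-1-\delta/2}.
\]
In $\int\psi\,\omega\,e^{i(p\rho-\mu\rho^2)}d\rho,$ integrate by parts once
outside an interval of length $\mu^{-\frac12}$ about the critical point.
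This shows that the contribution of $g^\sharp$ to $H_2$ is
\begin{equation}
O(\varepsilon\mu^{-\frac12}+\mu^{-1}\log\mu)=o(\mu^{-\frac12-2\delta}).
\label{6.8}\end{equation}

Now insert the smooth potential $g^\flat$ into one of the three legs of the
path in \eqref{6.3}. On the middle leg this gives an average of $g^\flat$
over an ellipsoid with foci $x$ and $x'.$ On an outer leg it gives an
integral over a paraboloid with focus $x$ or $x'.$ These depend smoothly on
the delay $s-\phi\ge0,$ and the surfaces collapse onto the legs when
$s=\phi.$ The effect is to replace $\delta_0(s-\phi)$ in \eqref{6.3} by
\[
-\tfrac12\,1_{\{s\ge\phi\}}\,Y(s,x,x').
\]
Here $Y$ is smooth, and at $s=\phi$ it equals the integral of $g^\flat$
along the broken ray.

Fix $r\ne r'.$ If $x$ and $x'$ are collinear with the origin then
$\phi\le2\max(r,r').$ Elsewhere $\bbS^2\times\bbS^2$ is a circle bundle over
the variables $\vartheta$ and $\sigma=(x+x')/|x+x'|,$ and
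\[
\phi=\ell(\cos\vartheta+\sin\vartheta)
+\ell(\cos\vartheta-\sin\vartheta)\,\theta\cdot\sigma.
\]
So the only critical value of $\phi$ above $2\max(r,r')$ is its maximum
$2\ell.$ This is attained on the circle $\vartheta=0,$ $\sigma=\theta,$
which is transversally non-degenerate. By the Morse lemma, $\rho T^2g^\flat$
at $\rho$ has the form \eqref{6.7}. The kernel in \eqref{6.4} is
$-4\pi\ell^{-1}D_+^{1/2}$ to leading order at $s=2\rho.$ It follows that
$c=-2Y/\rho$ on $D=0,$ with $Y$ evaluated on the critical circle.

On that circle $x\perp x'$ and $\theta=(x+x')/\ell.$ All three legs lie at
distance $b=rr'/\ell$ from the origin, and so
\[
Y=2\big(\mathcal I(\rho)+\mathcal I(r)+\mathcal I(r')\big)+O(\varepsilon),
\qquad
\mathcal I(a)=\int_0^{\sqrt{a^2-b^2}}g\big((b^2+t^2)^{\frac12}\big)\,dt.
\]
At $\rho=1$ and $D=0$ the total coefficient of $D_+^{\frac12}$ in
\eqref{6.6} is therefore $4\Omega+O(\varepsilon),$ where
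\[
\Omega=\mathcal I(1)+\mathcal I(r)+\mathcal I(r')-\bar g(r)-\bar g(r').
\]

We claim that $\Omega$ does not vanish identically as a function of
$\tau=r^2.$ Write $g_1(x)=\mathcal G(|x|^2)$ with $\mathcal G$ entire. We
have $b^2=\tau(1-\tau),$ and the upper limits in $\mathcal I(r)$ and
$\mathcal I(r')$ are $\tau$ and $1-\tau.$ So the last four terms of $\Omega$
are entire in $\tau.$ On the other hand
\[
\mathcal I(1)=(1-\tau+\tau^2)^{\frac12}
\int_0^1\mathcal G\big(b^2+(1-b^2)t^2\big)\,dt,
\]
and $1-\tau+\tau^2$ has simple zeros. If $\Omega\equiv0,$ the last integral
must vanish for all $b.$ Then $1_1g_1$ integrates to zero over every line,
which is impossible since $w_1'(1)=1.$

We now choose $r_1<r_2$ with $\Omega\ne0,$ then $r_*\in(r_2,1),$ and then
bump functions with small supports. Substituting \eqref{6.7} into $H_2$
produces the phase $e^{i\mu D}.$ The Fourier transform of $D_+^{\frac12}$
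is a non-zero multiple of $\mu^{-\frac32}.$ Any fixed number of derivatives
of $c$ and $c'$ is bounded by $C\varepsilon^{-C_0},$ with $C_0$ independent
of $\delta.$ Together with \eqref{6.8} this gives, for some $c_*\ne0,$
\[
H_2(V_1,V_2)=\mu^{-\frac12-2\delta}
\big(c_*+o(1)+O(\mu^{-1+3C_0\delta})\big).
\]
For small $\delta$ this contradicts \eqref{6.2} as $\mu\to\infty.$ This
proves the first statement of Theorem~\ref{fold}. The second follows from
the inverse function theorem, since $\cM'(V)$ is Fredholm of index zero.
\qed

\begin{thebibliography}{BCN}

\bibitem[Ag]{Ag} S. Agmon, \emph{Spectral properties of Schr\"odinger
operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa (4)
\textbf{2} (1975), 151--218.

\bibitem[AH]{AH} S. Agmon and L. H\"ormander, \emph{Asymptotic properties of
solutions of differential equations with simple characteristics},
J. Analyse Math. \textbf{30} (1976), 1--38.

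\bibitem[BM]{BM} I. Belti\c t\u a and A. Melin, \emph{Local smoothing for
the backscattering transform}, arXiv:0712.3865.

\bibitem[BCN]{BCN} A.-S. Bonnet-Ben Dhia, L. Chesnel and S. A. Nazarov,
\emph{Non-scattering wavenumbers and far field invisibility for a finite set
of incident/scattering directions}, arXiv:1410.8382.

\bibitem[Ch]{Ch} M. Christ, \emph{Nonuniqueness of weak solutions of the
nonlinear Schr\"odinger equation}, arXiv:math/0503366.

\bibitem[DS]{DS} C. De Lellis and L. Sz\'ekelyhidi, \emph{The Euler
equations as a differential inclusion}, Ann. of Math. \textbf{170} (2009),
1417--1436.

\bibitem[EW]{EW} V. Enss and R. Weder, \emph{The geometrical approach to
multidimensional inverse scattering}, J. Math. Phys. \textbf{36} (1995),
3902--3921.

\bibitem[ER1]{ER1} G. Eskin and J. Ralston, \emph{The inverse backscattering
problem in three dimensions}, Comm. Math. Phys. \textbf{124} (1989),
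169--215.

\bibitem[ER2]{ER2} G. Eskin and J. Ralston, \emph{Inverse backscattering},
J. Analyse Math. \textbf{58} (1992), 177--190.

\bibitem[GN]{GN} P. G. Grinevich and R. G. Novikov, \emph{Transparent
potentials at fixed energy in dimension two. Fixed-energy dispersion
relations for the fast decaying potentials}, Comm. Math. Phys. \textbf{174}
(1995), 409--446.

\bibitem[Ho]{Ho} L. H\"ormander, \emph{The analysis of linear partial
differential operators I}, Springer, 1983.

\bibitem[HZ]{HZ} G. Hu, Y. Zhang, T. Zheng and J. Zou, \emph{A
Paley-Wiener-type theorem with applications to inverse medium scattering for
the Schr\"odinger equation}, arXiv:2610.39142.

\bibitem[Ka]{Ka} T. Kato, \emph{Growth properties of solutions of the
reduced wave equation with a variable coefficient}, Comm. Pure Appl. Math.
\textbf{12} (1959), 403--425.

\bibitem[LM]{LM} F. Loran and A. Mostafazadeh, \emph{Perfect broadband
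invisibility in isotropic media with gain and loss}, arXiv:1705.00500.

\bibitem[MU]{MU} R. Melrose and G. Uhlmann, \emph{Generalized backscattering
and the Lax-Phillips transform}, arXiv:0712.4236.

\bibitem[Me]{Me} C. J. Mero\~no, \emph{Recovery of the singularities of a
potential from backscattering data in general dimension}, arXiv:1709.00748.

\bibitem[Na]{Na} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math.
\textbf{60} (1954), 383--396.

\bibitem[RU]{RU} Rakesh and G. Uhlmann, \emph{Uniqueness for the inverse
backscattering problem for angularly controlled potentials}, Inverse
Problems \textbf{30} (2014), 065005.

\bibitem[Ra]{Ra} A. G. Ramm, \emph{Uniqueness of the solution to inverse
scattering problem with backscattering data}, arXiv:1007.2918.

\bibitem[St]{St} P. Stefanov, \emph{Generic uniqueness for two inverse
problems in potential scattering}, Comm. Partial Differential Equations
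\textbf{17} (1992), 55--68.

\bibitem[Ya]{Ya} D. R. Yafaev, \emph{Mathematical scattering theory:
analytic theory}, Amer. Math. Soc., 2010.

\end{thebibliography}
\end{document}
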